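\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{\bf Anomalous Self-Similar Solutions \\ for fractional fast diffusion \\ below the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the extinction of solutions of $u_t+(-\Delta)^su^m=0$ in $\RN$, for $0<s<1$ and all $0<m<(N-2s)/(N+2s)$. Up to dilations and time translations, there is exactly one bounded, radially decreasing self-similar solution of finite mass. Its exponent is anomalous, and it concentrates at a point as it vanishes. Every bounded, radially decreasing solution of finite mass converges to it at the extinction time, uniformly in relative error. The proof rests on a new intersection comparison principle for fractional diffusion, which takes the place of Sturm's theorem.
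\end{abstract}

\section{Introduction}

We study nonnegative solutions of
\[
u_t+(-\Delta)^s u^m=0 \tag{M1}\label{M1}
\]
in $\RN$, with $0<s<1$ and $N>2s$. This is the first of the four fractional models of porous medium type whose self-similar solutions are compared by Stan, del Teso and V\'azquez in \cite{STV}, and we keep their label. Two exponents divide its theory,
$$
m_s=\frac{N-2s}{N+2s}\ <\ m_c=\frac{N-2s}{N}.
$$
For $m>m_c$ mass is conserved, and solutions of finite mass converge to self-similar solutions of type I, the Barenblatt solutions \cite{Vaz}. For $m<m_c$, solutions with bounded and integrable data vanish at a finite time $T$, see \cite{PQRV}.

The natural candidates to describe extinction are self-similar solutions of type II,
\begin{equation}\label{typeII}
U(x,t)=(T-t)^{\alpha}F\big(x\,(T-t)^{-\beta}\big),\qquad (1-m)\alpha+2s\beta=1 .
\end{equation}
No conservation law supplies a second relation between $\alpha$ and $\beta$. The exponent $\beta$ has to be found together with the profile, and for this reason it is called anomalous. In \cite{STV} the authors ask about the decay and support of self-similar profiles and, above all, whether such solutions govern the behaviour of general ones. In the extinction range one must first ask whether a profile of finite mass exists.

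For the classical equation, $s=1$, the anomalous solutions were found by King \cite{King}. Peletier and Zhang \cite{PZ} proved their existence and uniqueness, and Galaktionov and Peletier \cite{GP} proved that they attract a class of radial solutions of finite mass. The conformal case $m=m_s$, where $\beta=0$ and $F$ is explicit, was settled without symmetry by del Pino and S\'aez \cite{dPS}.

For $s<1$, the conformal case is due to Jin and Xiong \cite{JX}, and its sharp convergence rate to K\"onig and Yu \cite{KY}. For other $m<m_c$ there are a priori estimates and bounds on the extinction time \cite{BV,BBG}, uniqueness results \cite{BPQ}, and the explicit very singular solution of V\'azquez and Volzone \cite{VV}, which is neither bounded nor integrable. To our knowledge, neither an extinction profile of finite mass nor the exact extinction rate has been obtained for any $m<m_s$.

The present paper treats the whole range $0<m<m_s$. We call a function \emph{rearranged} if it is nonnegative, radial and nonincreasing in $|x|$. We prove that there is a unique $\beta$ for which \eqref{typeII} has a nontrivial rearranged profile $F\in L^1\cap L^\infty$. This $\beta$ is positive, the profile is unique up to dilations, and it decays like $|y|^{-(N-2s)/m}$ (Theorem \ref{ThmProfile}). Moreover, for every nontrivial rearranged datum in $L^1\cap L^\infty$ one of these solutions $U$ satisfies
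$$
\lim_{t\to T}\ \sup_{x\in\RN}\left|\frac{u(x,t)}{U(x,t)}-1\right|=0
$$
(Theorem \ref{ThmAsymp}). The same holds for all rearranged data that are negligible with respect to the very singular solution at zero and at infinity.

The classical theory relies on phase planes and on one-dimensional parabolic methods. These are not available here: the profile equation is nonlocal, and the number of zeros of a solution of the fractional heat equation can increase. Nodal bounds are known for some elliptic problems \cite{FLS}, but we need a parabolic statement. In Section \ref{SectSturm} we show that one exists if intersections are measured differently. We pass from solutions to their Riesz potentials, and average these against the equilibrium measures of balls. A single crossing property of the averages is then preserved in time (Theorem \ref{ThmSturm}).

Section \ref{SectPrelim} contains preliminary estimates. In Section \ref{SectScale} we construct a solution that lives on a single length scale along a sequence of times. Section \ref{SectMain} deduces the main theorems.

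\section{Preliminaries on Model 1}\label{SectPrelim}

Throughout, $0<m<m_s$. We write $L=(-\Delta)^s$, $r=|x|$, $g=u^m$ and
$$
n=N-2s,\qquad \kappa=\frac{2sm}{1-m}\in(0,n),\qquad \delta=\frac nm-N .
$$
The condition $m<m_s$ means that $\delta>2s$. The kernel of $L$ is $J(x)=c\,|x|^{-N-2s}$, and that of $L^{-1}$ is $G(x)=c_G|x|^{-n}$. The notation $f\asymp h$ means that $f/h$ lies between two positive constants.

\medskip

\noindent $\bullet$ \textbf{Known results.} We use the following facts.

(K1) For $0\le u_0\in L^1\cap L^\infty$, $u_0\not\equiv0$, there is a unique strong solution $u\in C([0,\infty);L^1)$. It is bounded, it is positive and continuous for $0<t<T$, and it vanishes from a finite time $T$ on. The solution map is an order preserving contraction in $L^1$. See \cite[Section 2]{PQRV}.

(K2) Rearranged data give rearranged solutions, by Aleksandrov's reflection principle \cite[Section 15]{Vaz}.

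(K3) The function $t^{-1/(1-m)}u$ is nonincreasing in $t$, see \cite{BC}.

(K4) Suppose that $1/K\le g\le K$ in a cylinder, and that $\int g\,(1+r)^{-N-2s}dx\le K$ during its time interval. Then all spatial derivatives of $g$ are bounded and H\"older continuous in interior cylinders, with bounds depending on $g$ only through $K$. For smooth data this regularity holds up to the initial time. These are the H\"older estimates \cite{CD} and the Schauder estimates \cite{MP} for $g_t+mg^{1-1/m}Lg=0$, applied to a cut-off of $g$; see also \cite{VPQR}.

From now on, a \emph{solution} is a nontrivial rearranged solution as in (K1), and $M(t)$ is its mass. A rearranged datum is \emph{regular} if it is smooth and $u_0^m\asymp(1+r)^{-n}$. Fix a rearranged $\zeta\in C_c^\infty$, $\zeta\not\equiv0$. The function $(1-Ct)^{1/(1-m)}(\ve\,G*\zeta)^{1/m}$ is a subsolution for large $C$. Hence, by (K4), solutions with regular data are smooth in $x$ up to the initial time.

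\medskip

\noindent $\bullet$ \textbf{Potentials.} We work with the potential $P=G*u$. Since $u$ is rearranged,
\begin{equation}\label{elem}
c\,r^{2s}u(x,t)\le P(x,t)\le \min\{P(0,t),\,CM(t)r^{-n}\}.
\end{equation}
The function $P(t_1)-P(t_2)-\int_{t_1}^{t_2}g\,dt$ is $s$-harmonic and belongs to $L^q$ for large finite $q$, so it vanishes. Therefore
\begin{equation}\label{pot}
P_t=-g=-(LP)^m,\qquad P(t)=\int_t^Tg\,dt'.
\end{equation}
If $Q\ge0$ is a supersolution of \eqref{pot} with $LQ\ge0$, then the inequality $P\le Q$ is preserved in time, because $LP>LQ$ at a positive maximum of $P-Q$.

We have $Lr^{-\kappa}=\ell\,r^{-\kappa-2s}$ with $\ell>0$. So, for a suitable $c_*>0$,
$$
P_*(x,t)=c_*(T-t)^{1/(1-m)}r^{-\kappa}
$$
solves \eqref{pot}. Its density $u_*=LP_*$ is the very singular solution. When the extinction time is shifted to $0$, we use the commuting scalings
$$
S_{\sigma,\lambda}P(x,t)=\sigma^{1/(1-m)}\lambda^{-\kappa}P(x/\lambda,\,t/\sigma),\qquad P_\lambda=S_{1,\lambda}P .
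$$
They map solutions to solutions.

\begin{lem}\label{LemBounds}
Let $u$ be a solution and $0\le t_0<t<T$.

{\rm (i)} $(1-m)(t-t_0)\,g(t)\le P(t_0)$ and $P(t)\le (T/t)^{m/(1-m)}(T-t)\,g(t)$.

{\rm (ii)} $\max_x P/P_*\ge1$. For $t\ge T/2$ we have $P+(T-t)g\le CP_*$, with $C=C(N,s,m)$.

{\rm (iii)} Let $P(x,0)\le K(1+r)^{-n}$, and let $I\subset(0,T)$ be compact. For $t\in I$,
$$
P\asymp g\asymp(1+r)^{-n},\qquad |\nabla^ku|\le C_k(1+r)^{-N-\delta-k},\qquad \lim_{r\to\infty}r^nP=c_GM(t).
$$
The constants and the rate of convergence depend on $u$ only through $K$ and $T$. In particular, $u(t)$ is regular for $0<t<T$.
\end{lem}

\begin{proof}
(i) Integrate $P_t=-g$ over $(t_0,t)$ and over $(t,T)$, and use (K3).

(ii) For $\theta<1$, the function $\theta P_*(\cdot,t)$ is the potential of a very singular solution that vanishes before $T$. So it cannot lie above $P(\cdot,t)$. For $t\ge T/2$, (i) and \eqref{elem} give $P\le C(T-t)g\le C(T-t)(r^{-2s}P)^m$, which yields the upper bounds.

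(iii) The upper bounds for $P$ and $g$ follow from $P_t\le0$ and (i). By (ii), $P\ge P_*$ at some radius, and the upper bound confines this radius to a compact subset of $(0,\infty)$. Thus $P\ge c$ in a fixed ball, and so is $u$, by (i). It follows that $P\ge c(1+r)^{-n}$, and (i) gives the same for $g$. For the derivatives we use (K4). At points with $|x|=4\rho$ large we apply it to $\rho^ng(x+\rho z,t+\rho^{-\delta}\tau)$, which solves the same equation in $(z,\tau)$. The limit follows from $u\le C(1+r)^{-N-\delta}$.
\end{proof}

\begin{lem}\label{LemComp}
Let $u_k$ be solutions on $[-1,0)$ with extinction time $0$, such that $P_k(x,-1)\le K(1+r)^{-n}$. For $-1<t<0$ a subsequence converges, in $L^1$ and in $C^\infty_{\rm loc}$, to a solution $u$ with extinction time $0$, and the potentials converge in $C^\infty_{\rm loc}$. The mass $M$ of $u$ is locally Lipschitz. Whenever $M'(t)$ exists,
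\begin{equation}\label{tail}
r^ng_k(x,t)\to-c_GM'(t)>0\qquad\text{as } k,r\to\infty,
\end{equation}
and $u_k(t)/u(t)\to1$ uniformly in $\RN$. In particular, $r^ng\to-c_GM'(t)$ for any solution at such times.
\end{lem}

\begin{proof}
Compactness and the Lipschitz bound follow from Lemma \ref{LemBounds}. The limit is a solution by $L^1$ contraction. For small $h>0$, (K3) gives
$$
(1-Ch)\frac{P_k(t)-P_k(t+h)}h\le g_k(t)\le(1+Ch)\frac{P_k(t-h)-P_k(t)}h .
$$
Multiply by $r^n$, let $k,r\to\infty$, and then let $h\to0$. This proves \eqref{tail}. The same argument applies to a single solution. Together with local convergence, this gives the convergence of $u_k/u$.
\end{proof}

\section{An intersection comparison principle}\label{SectSturm}

\subsection{Equilibrium averages}

Let $\mu_r(x)=c\,(r^2-|x|^2)^{-s}$ for $|x|<r$, and $\mu_r=0$ elsewhere. By a theorem of M.~Riesz \cite[Chapter II]{Landkof}, we can choose $c$ so that $G*\mu_r=1$ in $B_r$ for every $r$. Write $\int\mu_r=\omega r^n$. For a radial function $f$ we define
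$$
\bar f(r)=\frac1{\omega r^n}\int f\mu_r\,dx,\qquad \sH f=\frac{(r^n\bar f\,)'}{nr^{n-1}},\qquad \sD f=-\frac{\bar f'}{nr}.
$$
Thus $\bar f=\sH f+r^2\sD f$. If $f$ is smooth, these functions are continuous up to $r=0$, where $\sH f=f(0)$ and $\sD f$ is a negative multiple of $f''(0)$.

Note that $\sH f$ is the average of $f+x\cdot\nabla f/n$. So $\sH f(r)$ and $\sD f(r)$ depend only on the values of $f$ in $B_r$. If $f(r)=0$, integration by parts and the homogeneity of $\mu_r(x)$ in $(r,x)$ give
\begin{equation}\label{Hzero}
n\omega r^{n-1}\,\sH f(r)=-\int_{B_r}f\,|\partial_r\mu_r|\,dx .
\end{equation}

A radial function $v$ is \emph{admissible} if it is smooth for $r>0$ and $|v^{(k)}(r)|\le C_kr^{-\kappa-2s-k}$ for all $k\ge0$. Solutions are admissible at positive times. The next lemma writes such a function as a superposition of equilibrium measures. It is a form of the classical factorization of radial Riesz potentials into Abel integrals \cite{Rubin}, and we prove it in the Appendix.

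\begin{lem}\label{LemLayers}
Let $f=f_\infty+G*v$, with $f_\infty$ constant and $v$ admissible. Put $\Lambda=-(\sH f)'$.

{\rm (i)} $\sH f(r)=f_\infty+c\int_0^\infty v(\sqrt{r^2+y}\,)\,y^{s-1}dy$, with $c=c(N,s)>0$.

{\rm (ii)} $v=\int_0^\infty\Lambda(\rho)\mu_\rho\,d\rho$ and $r^{n+2}\sD f(r)=\int_0^r\rho^n\Lambda(\rho)\,d\rho$.

{\rm (iii)} If $\sH f\ge0$ everywhere, then $f\ge0$.

{\rm (iv)} If $f_\infty=0$ and $v=O(r^{-N-\delta})$, then $r^n\bar f$ and $r^{n+2}\sD f$ tend to $\omega^{-1}\int v$ as $r\to\infty$.
\end{lem}

If $v\not\equiv0$ is also smooth and rearranged, (i) and (ii) show that $\sD f>0$ on $[0,\infty)$. Hence the potential of a solution satisfies, at each time $0<t<T$,
\begin{equation}\label{HD}
\sH P\asymp(1+r)^{-n-\delta},\qquad \sD P\asymp(1+r)^{-n-2}.
\end{equation}

\subsection{The single crossing property}

We say that a radial function $w$ belongs to the class $\cS$ if
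$$
\text{there is no } r>0 \text{ such that }\quad \sH w(r)>0>\sD w(r).
$$
For $w\in\cS$ we have $\bar w'\le0$ where $\bar w>0$, and $(r^n\bar w)'\le0$ where $\bar w<0$. Writing $\bar w=\bar w_+-\bar w_-$, we obtain that
\begin{equation}\label{mono}
\bar w_+\ \text{is nonincreasing and}\ r^n\bar w_-\ \text{is nondecreasing}.
\end{equation}
In particular $\bar w$ changes sign at most once, from $+$ to $-$. The class $\cS$ is invariant under dilations and positive multiples, and it is closed under $C^1_{\rm loc}$ convergence.

We call $r\ge0$ a \emph{contact radius} of $w$ if $\sH w(r)\ge0\ge\sD w(r)$. The following computation is the basis of the paper.

\begin{lem}\label{LemContact}
Let $w=w_\infty+G*v\in\cS$, with $w_\infty$ constant and $v$ admissible, and let $r$ be a contact radius. Let $a$ be radial, and positive, smooth and nondecreasing for $|x|>0$. If $r=0$, assume that $a$ and $w$ are smooth at the origin and that $a(0)>0$. Then
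$$
\sH(av)(r)\ge0\ge\sD(av)(r),
$$
and both inequalities are strict unless $v\equiv0$.
\end{lem}

\begin{proof}
Put $H=\sH w$ and $E(\rho)=\rho^{n+2}\sD w(\rho)$. Then $\bar w=H+\rho^{-n}E$, $H'=-\Lambda$, $E'=\rho^n\Lambda$ and $E(0+)=0$. At each $\rho$ either $H\le0$ or $E\ge0$. It follows that $H\le\bar w_+$ and $E\ge-\rho^n\bar w_-$. At $\rho=r$ the reverse inequalities hold, because $H\ge0\ge E$ there. By \eqref{mono},
\begin{equation}\label{touch}
H(\rho)\le H(r)\ \text{ for }\rho\ge r,\qquad E(\rho)\ge E(r)\ \text{ for }\rho\le r .
\end{equation}

(1) Let $r>0$. The two inequalities \eqref{touch} force $\Lambda(r)=0$. In $B_r$ we split
$$
v=v_1+v_2,\qquad v_1=\int_0^r\Lambda\mu_\rho\,d\rho,\qquad v_2=\int_r^\infty\Lambda\mu_\rho\,d\rho .
$$
Since $\Lambda(r)=0$, both parts are $C^1$ up to $|x|=r$, and $v_1(r)=0$.

Integration by parts in $\rho$ gives, for $|x|<r$,
$$
v_2(x)=\int_r^\infty\big(H(r)-H(\rho)\big)\,|\partial_\rho\mu_\rho(x)|\,d\rho .
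$$
By \eqref{touch}, $av_2$ is nonnegative and nondecreasing in $B_r$. So $\sH(av_2)(r)\ge0\ge\sD(av_2)(r)$, with strict inequalities unless $\Lambda=0$ on $(r,\infty)$.

For the inner part, let $\varphi$ be either $a\mu_r$ or $a|\partial_r\mu_r|$. These functions are positive and strictly increasing in $B_r$, hence so is $\bar\varphi$ on $(0,r)$. Near $r$ we have $\bar\varphi(\rho)=O((r-\rho)^{-2s})$ and $\Lambda(\rho)=O(r-\rho)$. We may therefore use Fubini's theorem and integrate by parts:
$$
\frac1\omega\int_{B_r}v_1\varphi\,dx=\int_0^rE'\bar\varphi\,d\rho=\bar\varphi(0+)E(r)+\int_0^r\big(E(r)-E(\rho)\big)\,d\bar\varphi(\rho)\le0 .
$$
The inequality is strict unless $\Lambda=0$ on $(0,r)$. The first choice of $\varphi$ gives $\overline{av_1}(r)\le0$. The second gives $\sH(av_1)(r)\ge0$, by \eqref{Hzero}. Subtracting, we get $\sD(av_1)(r)\le0$. We conclude by adding the two parts.

(2) Let $r=0$ and $z=w(0)-w$. By \eqref{touch}, $\sH z\ge0$, so $z\ge0$. The contact condition gives $z''(0)\le0$, and therefore $z=O(|x|^4)$. Then
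$$
v(0)=\int zJ\,dx,\qquad \Delta v(0)=\int z\,\Delta J\,dx .
$$
Since $\Delta J>0$ away from the origin, both numbers are positive unless $z\equiv0$. As $a''(0)\ge0$, the same is true of $(av)(0)$ and $(av)''(0)$.
\end{proof}

\begin{teor}\label{ThmSturm}
Let $a(x,t)>0$ be radial and nondecreasing in $|x|$, and let $w=G*v$ be a radial solution of
$$
w_t+a\,(-\Delta)^sw=0,\qquad t_0\le t\le t_1 .
$$
Assume that $a$, $w$, $w_t$ and their spatial derivatives are continuous in $\RN\times[t_0,t_1]$, that $|v|\le Cr^{-\kappa-2s}$, and that $v(t)$ is admissible for $t>t_0$. If $w(t_0)\in\cS$, then $w(t)\in\cS$ for all $t\in(t_0,t_1]$. Moreover, for such $t$ the function $w(t)$ has no contact radius unless it vanishes identically.
\end{teor}

\begin{proof}
Let $\chi=K-G*\zeta$, with $K>\max G*\zeta$. By Lemma \ref{LemLayers}, $\sH\chi\ge c$ and $\sD\chi\le-c(1+r)^{-n-2}$. The function $a\zeta$ is smooth with compact support, so $|\sH(a\zeta)|\le C$ and $|\sD(a\zeta)|\le C(1+r)^{-N-2}$. For large $A$ we thus have $\sH(A\chi-a\zeta)>0>\sD(A\chi-a\zeta)$ for all $r\ge0$ and $t\in[t_0,t_1]$. The function $w^\ve=w-\ve e^{At}\chi$ satisfies
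$$
w^\ve_t=-aLw^\ve-\ve e^{At}(A\chi-a\zeta).
$$
It has no contact radius at time $t_0$. Also, $\sH w^\ve<0$ for large $r$, uniformly in $t$.

Suppose that a contact radius $r$ appears at a first time $t>t_0$. Then $w^\ve(t)\in\cS$, and Lemma \ref{LemContact} gives $\partial_t\sH w^\ve<0<\partial_t\sD w^\ve$ at $(r,t)$. So $r$ was already a contact radius slightly earlier, a contradiction. Letting $\ve\to0$, we obtain $w(t)\in\cS$.

If $w(t)\not\equiv0$ had a contact radius, the strict inequalities of Lemma \ref{LemContact} would show in the same way that $w\notin\cS$ slightly before $t$.
\end{proof}

\subsection{Consequences for Model 1}

The difference $w=P_1-P_2$ of the potentials of two solutions satisfies $w_t+aLw=0$, with
\begin{equation}\label{coef}
a=m\int_0^1\big(\theta u_1+(1-\theta)u_2\big)^{m-1}d\theta .
\end{equation}
This coefficient is nondecreasing in $r$, because $m<1$ and the solutions are rearranged. So Theorem \ref{ThmSturm} applies from any time at which both solutions are regular, until one of them vanishes.

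To check the initial condition we use the \emph{steepness}
$$
\Theta_P=\frac{r^2\sD P}{\sH P}=\frac{\bar P}{\sH P}-1 .
$$
The definition of $\cS$ shows at once that
\begin{equation}\label{crit}
\Theta_{P_1}(r)\ge\Theta_{P_2}(r/\lambda)\ \text{ for all }r\quad\Longrightarrow\quad P_1-AP_2(\cdot/\lambda)\in\cS\ \text{ for all }A>0 .
\end{equation}
By \eqref{HD}, $\Theta_P\asymp r^2(1+r)^{\delta-2}$. Hence any two solutions, taken at positive times before extinction, satisfy \eqref{crit} for all large $\lambda$.

\begin{lem}\label{LemSameT}
Let $u_1,u_2$ be solutions with the same extinction time $T$. Suppose that $w=P_1-P_2$ belongs to $\cS\setminus\{0\}$ at a time $t_0\in(0,T)$. Then
$$
P_1(0,t_0)>P_2(0,t_0)\qquad\text{and}\qquad M_1(t_0)<M_2(t_0).
$$
\end{lem}

\begin{proof}
Let $u_3$ be the solution that equals $(u_1+u_2)/2$ at time $t_0$, and let $T_3$ be its extinction time.

(1) We claim that $T_3<T$. By concavity of $u^m$, the function $Q=(P_1+P_2)/2$ is a supersolution of \eqref{pot}. So $z=Q-P_3\ge0$. At time $t_0$, the derivative $z_t=g_3-(g_1+g_2)/2$ is positive wherever $u_1\ne u_2$. Fix $t_1>t_0$ close to $t_0$, so that $z(t_1)\not\equiv0$. At a zero of $z(t_1)$ we would have $Lz<0$, that is, $u_3>(u_1+u_2)/2$. This gives $z_t>0$, which is impossible. Thus $z(t_1)>0$.

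In particular $\bar z\ge cr^{-N}$ for large $r$ at time $t_1$. On the other hand, $\sH z=O(r^{-n-\delta})$. If $\int Lz$ were zero, Lemma \ref{LemLayers}(iv) would give
$$
\bar z=-nr^{-n}\int_r^\infty\rho^{n-1}\sH z\,d\rho=O(r^{-n-\delta}).
$$
This is impossible, because $\delta>2s$. So $r^nz$ has a positive limit, and $P_3(t_1)\le\theta Q(t_1)$ for some $\theta<1$. The supersolution $\theta Q(x,t_1+\theta^{m-1}(t-t_1))$ vanishes before $T$, which proves the claim.

(2) If $w(0,t_0)\le0$, then $\sH w\le\bar w_+=0$, so $w(t_0)\le0$. Then $P_1\le P_3$ and $T\le T_3$, against (1).

(3) Suppose that $M_1(t_0)\ge M_2(t_0)$. The function $W=P_3-P_2$ equals $w/2$ at $t_0$, so it stays in $\cS$ up to $T_3$. The difference of masses $d=M_3-M_2$ satisfies $d(t_0)\ge0>d(T_3)$. Hence there is a time at which $d<0$ and $d'<0$. At that time Lemma \ref{LemComp} gives $LW>0$ for large $r$. By Lemma \ref{LemLayers}(i) and (iv), $\sH W>0>\sD W$ for large $r$, a contradiction.
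\end{proof}

\section{A solution with a single length scale}\label{SectScale}

A solution might approach extinction while staying close to $P_*$ over an ever larger range of scales. Here we exclude this for one particular solution. Arguments of this kind are familiar in the theory of travelling fronts: one starts from a steep datum, as in \cite{DGM}, and shows that an unstable intermediate state is invaded from both sides, as in \cite{FZ}.

\begin{prop}\label{PropScale}
There are a solution with extinction time $0$ and scalings $S_k=S_{\sigma_k,\lambda_k}$, with $\sigma_k\to\infty$, such that
\begin{equation}\label{single}
S_kP(x,-1)\le K(1+r)^{-n}\qquad\text{for all }k .
\end{equation}
\end{prop}

We take the solution with the regular datum $u_0=(1+r^2)^{-b}$, $b=n/(2m)$, and work on its time interval $(0,T)$.

\medskip

\noindent $\bullet$ \textbf{A monotone quotient.} By Lemma \ref{LemLayers}(i), the initial potential $P_0$ satisfies $\sH P_0=c(1+r^2)^{s-b}$. Therefore
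$$
1+\Theta_{P_0}(r)=n\int_0^1\theta^{n-1}\Big(\frac{1+r^2}{1+\theta^2r^2}\Big)^{b-s}d\theta
$$
is increasing. For $\lambda>1$ and $j\in\mathbb R$, \eqref{crit} and Theorem \ref{ThmSturm} give
$$
P(\cdot,t)-\lambda^{-\kappa-j}P\big(\cdot/\lambda,\,\lambda^{(1-m)j}t\big)\in\cS
$$
as long as both terms are positive. Differentiating at $\lambda=1$, we find that
$$
\kappa P+rP_r+j\big(P+(1-m)tg\big)\in\cS\qquad\text{for every }j\in\mathbb R .
$$
The average of this function can only change sign from $+$ to $-$. Since $j$ is arbitrary,
\begin{equation}\label{quot}
\frac{\kappa\bar P+r\bar P_r}{\bar P+(1-m)t\bar g}\quad\text{is nonincreasing in } r .
\end{equation}

\medskip

\noindent $\bullet$ \textbf{Logarithmic variables.} For $t\ge T/2$ put $\xi=\log r$, $\tau=-\log(T-t)$ and $P=P_*\phi$. Define linear operators in the variable $\xi$ by
$$
\cL\phi=\frac{LP}{LP_*},\qquad \mathcal E\phi=\frac{\bar P}{\bar P_*},\qquad \cH\phi=\frac{\sH P}{\sH P_*},\qquad \cD\phi=\frac{\sD P}{\sD P_*}.
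$$
They are convolution operators that preserve constants, and they commute. The kernel of $\mathcal E$ is a probability density with an exponential tail. With $\psi=\mathcal E\phi$ we have
\begin{equation}\label{eqphi}
(1-m)\phi_\tau=\phi-(\cL\phi)^m,\qquad \cH\phi=\psi+\frac{\psi_\xi}{n-\kappa},\qquad \cD\phi=\psi-\frac{\psi_\xi}\kappa .
\end{equation}
For a unit vector $e$,
$$
\cL f(\xi)=f(\xi)+\frac1\ell\,{\rm P.V.}\int J(e-y)\,|y|^{-\kappa}\big(f(\xi)-f(\xi+\log|y|)\big)\,dy .
$$
By Taylor's formula, each $\cT\in\{\cL,\cH,\cD\}$ has an expansion
\begin{equation}\label{taylor}
\cT f=f+t_1f'+t_2f''+O\big(\|f'''\|_\infty+\|f''''\|_\infty\big).
\end{equation}
For $\cL$ we write $t_1=\ell_1$ and $t_2=-\ell_2$, and note that $\ell_2>0$.

We have $\phi\le C\psi$, because $P\le\bar P$. We also have $0\le\cH\phi,\cD\phi\le C\psi$, because $\bar P=\sH P+r^2\sD P$ and both terms are positive. By Lemma \ref{LemBounds}, there is $c_1\in(0,1/4)$ with $4c_1\le\max_\xi\psi\le C$ for all $\tau$. Moreover, $\psi\to0$ as $|\xi|\to\infty$, locally uniformly in $\tau$.

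Property \eqref{quot} says that $\psi_\xi/Z$ is nonincreasing in $\xi$, where
$$
Z=(T-t)\big(\bar P+(1-m)t\bar g\big)/\bar P_* .
$$
Lemma \ref{LemBounds} gives $c\psi\le Z\le C$. Consequently, for $\eta>0$,
\begin{equation}\label{slopes}
\begin{aligned}
\psi_\xi(\xi)=-\eta\quad&\Longrightarrow\quad\psi_\xi\le-c\eta\psi\ \text{ on }[\xi,\infty),\\
\psi_\xi(\xi)=\eta\quad&\Longrightarrow\quad\psi_\xi\ge c\eta\psi\ \text{ on }(-\infty,\xi].
\end{aligned}
\end{equation}
So $\{\psi\ge c_1\}$ is an interval $[\xi_1(\tau),\xi_2(\tau)]$. Its endpoints are continuous in $\tau$, since $\psi_\xi\ne0$ there. Integrating \eqref{slopes} up to the endpoints, we get
\begin{equation}\label{flat}
\psi_\xi\ge-\frac C{\xi_2-\xi}\ \text{ for }\xi<\xi_2,\qquad \psi_\xi\le\frac C{\xi-\xi_1}\ \text{ for }\xi>\xi_1 .
\end{equation}

\begin{lem}\label{LemWidth}
The width $W(\tau)=\xi_2-\xi_1$ does not tend to infinity as $\tau\to\infty$.
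\end{lem}

\begin{proof}
Suppose that it does.

(1) \emph{The height of the plateau.} By concavity of the power in \eqref{eqphi},
$$
\psi_\tau\ge\psi-1+\frac m{1-m}(1-\cL)\psi .
$$
Fix a probability density $\varrho\in C_c^\infty(0,1)$. For $0<h<1$ and $\xi_0\in\mathbb R$, let $\varrho_h=h\varrho(h(\xi-\xi_0))$ and $I(\tau)=\int(\psi-1)\varrho_h\,d\xi$. By Taylor's formula, the transpose of $1-\cL$ maps $\varrho_h$ to a function with $L^1$ norm at most $Ch$. Hence $I'\ge I-Ch$. Since $I$ is bounded for all large $\tau$, we must have $I\le Ch$.

A maximum point of $\psi$ is at distance at least $W/2$ from one of the endpoints. By \eqref{flat}, $\psi\ge\max\psi-CW^{-1/2}$ on some interval of length $W^{1/2}$. Taking $h=W^{-1/2}$, we obtain
\begin{equation}\label{height}
\max_\xi\psi\le1+CW^{-1/2}.
\end{equation}

(2) \emph{Barriers.} Fix $C_1>2+\sup\cD\phi+\sup\cH\phi$. Let $B$ be smooth and nondecreasing, equal to $c_1/2$ on $(-\infty,0]$ and to $C_1$ on $[1,\infty)$. Put
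$$
\phi^b=B\big(\pm\ve(\xi-X(\tau))\big),\qquad X'=\frac{m\ell_1}{1-m}.
$$
Note that the speed is the same for both signs. For small $\ve$ the function $u^b=u_*\cL\phi^b$ is positive, decreasing and admissible. Its potential is $P^b=P_*\phi^b$, and
$$
P^b_t+(LP^b)^m=\frac{P_*\,\mathcal R}{(1-m)(T-t)},\qquad \mathcal R=(1-m)\phi^b_\tau-\phi^b+(\cL\phi^b)^m .
$$
Let $\cT$ be $\cD$ or $\cH$, and let $\Phi=\cT\phi^b=B+O(\ve)$. We claim that $B$ and $\ve$ can be chosen so that
\begin{equation}\label{super}
\cT\mathcal R>0\qquad\text{wherever }\ \Phi\le1+\ve^3 .
\end{equation}

Write $y^m=1+m(y-1)-q(y)$. In the linear part of $\mathcal R$ the terms of order $\ve$ cancel, by the choice of $X'$. So \eqref{taylor} gives
$$
\cT\mathcal R=(1-m)(1-\Phi)-m\ell_2\ve^2B''-\cT[q(\cL\phi^b)]+O(\ve^3).
$$
It also gives $\cT\cL\phi^b=\Phi\pm\ve\ell_1B'+O(\ve^2)$ and
$$
\cT[q(\cL\phi^b)]=q(\cT\cL\phi^b)+\big(t_2-t_1^2/2\big)\,\ve^2q''(B)B'^2+O(\ve^3).
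$$
Recall that $q(1)=q'(1)=0$. Where $|B-1|\le1/4$ we therefore have
$$
\cT\mathcal R\ge(1-m)(1-\Phi)-C_0(1-\Phi)^2+\ve^2\big(-m\ell_2B''-C_0B'^2\big)-O(\ve^3),
$$
with $C_0$ independent of $B$.

Choose $B$ so that it equals $1$ at a single point, and so that $-m\ell_2B''>C_0B'^2$ at that point. If $\eta>0$ is small, the last inequality proves \eqref{super} on $\{|B-1|\le\eta\}$ for small $\ve$. On $\{B\le1-\eta\}$ we have $\cT\mathcal R=B^m-B+O(\ve)>0$. On $\{B\ge1+\eta\}$ we have $\Phi>1+\ve^3$. This proves the claim. We fix $\ve$ so small that also $|\Phi-B|\le c_1/4$.

(3) \emph{The left endpoint.} Take the sign $+$ and $\cT=\cD$. By \eqref{flat} there is $A>0$ such that $\cD\phi>3c_1/4$ on $[\xi_1+A,\xi_2]$. By \eqref{flat} and \eqref{height} there is $\tau_0$ such that, for $\tau\ge\tau_0$, we have $W>A+1/\ve$ and
\begin{equation}\label{below}
\cD\phi\le1+\ve^3\qquad\text{for }\xi\le\xi_1+A+1/\ve .
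\end{equation}
Place $X(\tau_0)$ so far to the left that, at time $\tau_0$,
$$
\xi_1>X-A\qquad\text{and}\qquad \cD\phi<\Phi\ \text{ on }\mathbb R .
$$
Suppose that one of these inequalities fails at a first time. If $\xi_1=X-A$ at that time, then $\cD\phi>3c_1/4\ge\Phi$ at $\xi=X$, which is impossible.

So $\cD\phi$ touches $\Phi$ from below at some point $\xi=\log r$. By the choice of $C_1$ we have $\xi\le X+1/\ve\le\xi_1+A+1/\ve$. Then \eqref{below} and \eqref{super} give $\cD\mathcal R>0$ at this point. The function $w=P^b-P$ satisfies $\sD w\ge0$, with equality at $r$. After adding a constant, it is an element of $\cS$ with contact radius $r$. Lemma \ref{LemContact} gives $\sD(aLw)(r)\le0$, where $a$ is the coefficient \eqref{coef} for $u^b$ and $u$. Hence
$$
\partial_t\sD w=-\sD(aLw)+\frac{\sD P_*\ \cD\mathcal R}{(1-m)(T-t)}>0
$$
at the touching point. This is a contradiction, because $\sD w$ was positive earlier. Thus $\xi_1>X-A$ for all $\tau\ge\tau_0$.

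(4) \emph{The right endpoint.} Take the sign $-$ and $\cT=\cH$, and place the barrier far to the right, at a position $\widetilde X(\tau)$. We repeat the argument with the two endpoints exchanged. At a first touching point, $w=P-P^b$ satisfies $\sH w\le0$, with equality at $r$. Then $w\in\cS$ and $\bar w\le0$, so $r$ is a contact radius. Lemma \ref{LemContact} and \eqref{super} give $\partial_t\sH w<0$ there, again a contradiction. Thus $\xi_2<\widetilde X+A$ for large $\tau$.

Since $\widetilde X-X$ is constant, $W$ is bounded, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropScale}]
Take $\tau_k\to\infty$ with $W(\tau_k)\le C$. At these times $\psi$ rises from $c_1$ to at least $4c_1$ and returns within a bounded interval. By the mean value theorem and \eqref{slopes}, $\phi\le C\psi\le Ce^{-c|\xi-\xi_1|}$. Shift the extinction time to $0$, and rescale so that the $k$-th time becomes $t=-2$ and $\xi_1$ becomes $0$. The rescaled potentials satisfy $P(x,-2)\le Cr^{-p}$ for all $p$ in a neighbourhood of $\kappa$, uniformly in $k$.

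If $P\le Cr^{-p}$ at some time, Lemma \ref{LemBounds}(i) gives $u\le Cr^{-p/m}$ at any later time. Then $P\le Cr^{-p'}$ with $p'=p/m-2s$, provided that $0<p'<n$. Note that $p'-\kappa=(p-\kappa)/m$. We iterate on both sides of $\kappa$, with starting exponents chosen so that the values $0$ and $n$ are never hit. After a fixed number of steps we have $u(x,-1)\le C\min\{r^{-p_1},r^{-p_2}\}$, with $p_1<2s$ and $p_2>N$. This bounds $P(0,-1)$ and $M(-1)$, and \eqref{single} follows from \eqref{elem}.
\end{proof}

\section{The anomalous solution and asymptotic behaviour}\label{SectMain}

We can now prove the main results. For a profile $F$ we write $F_\lambda(y)=\lambda^{-2s/(1-m)}F(y/\lambda)$.

\begin{teor}\label{ThmProfile}
Let $0<s<1$, $N>2s$ and $0<m<(N-2s)/(N+2s)$.

{\rm (i)} There is a unique $\beta\in\mathbb R$ for which \eqref{M1} has a solution of the form \eqref{typeII} with a nontrivial rearranged profile $F\in L^1\cap L^\infty$. The profile is unique up to the dilations $F_\lambda$.

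{\rm (ii)} The profile is smooth and positive, it solves $(-\Delta)^sF^m=\alpha F-\beta\,y\cdot\nabla F$, and $|y|^{(N-2s)/m}F(y)$ has a finite positive limit as $|y|\to\infty$.

{\rm (iii)} The exponent satisfies $0<\beta\le\dfrac1{2(1-m+sm)}$.
\end{teor}

\begin{teor}\label{ThmAsymp}
Under the same assumptions, let $u$ be the solution of \eqref{M1} with a nontrivial rearranged datum $u_0\in L^1\cap L^\infty$, and let $T$ be its extinction time. Then there is $\lambda>0$ such that
\begin{equation}\label{conv}
\lim_{t\to T}\ \sup_{x\in\RN}\left|\frac{u(x,t)}{(T-t)^\alpha F_\lambda\big(x\,(T-t)^{-\beta}\big)}-1\right|=0 .
\end{equation}
\end{teor}

\noindent {\sl Comments.} It follows that $\|u(t)\|_q\sim C_q(T-t)^{\alpha+N\beta/q}$ for all $1\le q\le\infty$. Since $\beta>0$, we have $\alpha<1/(1-m)$. So the maximum decays more slowly than separation of variables would suggest, and $u(t)/M(t)$ tends to a Dirac mass at the origin.

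\medskip

Both theorems come from one sliding lemma.

\begin{lem}\label{LemSlide}
Let $P$ and $Q$ be the potentials of two solutions with extinction time $0$. There is $\lambda_*>0$ with the following property. Suppose that scalings $S_k$ with $\sigma_k\to\infty$ satisfy \eqref{single}, and that $S_kP\to\widetilde P$ in the sense of Lemma \ref{LemComp}. Then $S_kQ\to\widetilde P_{\lambda_*}$ in the same sense.
\end{lem}

\begin{proof}
Let $\mathcal I$ be the set of $\lambda>0$ such that $Q-P_\lambda\in\cS$ for all $t<0$ close to $0$. By Theorem \ref{ThmSturm} it is enough to check this at one time. By \eqref{crit}, $\mathcal I$ contains all large $\lambda$. For the same reason, there is a small $\lambda_0>0$ such that $P_{\lambda_0}-Q\in\cS$ near $t=0$. For $\lambda\in\mathcal I$ and $t$ close to $0$, Lemma \ref{LemSameT} gives
$$
\lambda^{-\kappa}P(0,t)\le Q(0,t)\le\lambda_0^{-\kappa}P(0,t),\qquad M_Q(t)\le\lambda^{n-\kappa}M_P(t).
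$$
Hence $\lambda_*=\inf\mathcal I\ge\lambda_0$. By \eqref{elem}, the sequence $S_kQ$ also satisfies a bound of the form \eqref{single}.

Let $\widetilde Q$ be the limit of a subsequence. Since $\cS$ is closed, $w=\widetilde Q-\widetilde P_{\lambda_*}$ belongs to $\cS$ for $-1<t<0$. We must show that $w\equiv0$.

If not, Lemma \ref{LemSameT} shows that $d(t)=\int Lw\,dx$ is negative at some time. Since $d(t)\to0$ as $t\to0$, there is a time $t_1$ at which both masses are differentiable, $d(t_1)<0$ and $d'(t_1)>0$. Consider
$$
w_k=S_k\big(Q-P_{\lambda_*-1/k}\big)(\cdot,t_1).
$$
By \eqref{tail} there is $R$ such that $Lw_k<0$ for $r\ge R$ and large $k$. Therefore $\sH w_k<0$ for $r\ge R$. By Theorem \ref{ThmSturm}, $w(t_1)$ has no contact radius. Since $w_k\to w(t_1)$ in $C^2_{\rm loc}$, the function $w_k$ has none in $[0,R]$ for large $k$. Thus $w_k\in\cS$, which means that $\lambda_*-1/k\in\mathcal I$. This contradicts the definition of $\lambda_*$.
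\end{proof}

\begin{proof}[Proof of Theorems \ref{ThmProfile} and \ref{ThmAsymp}]
(1) \emph{Existence.} Take $P$ and $S_k$ from Proposition \ref{PropScale}, and a subsequence along which $S_kP\to\widetilde P$. For $\sigma\ge1$, apply Lemma \ref{LemSlide} to $Q=S_{\sigma,1}P$. Since the scalings commute, we obtain
$$
S_{\sigma,1}\widetilde P=\widetilde P_{\lambda(\sigma)}\qquad\text{for }-1<t<0
$$
and some $\lambda(\sigma)>0$. Evaluating at $x=0$, we see that $\lambda(\sigma)$ is uniquely determined, continuous and multiplicative. So $\lambda(\sigma)=\sigma^{-\beta}$ for some $\beta\in\mathbb R$. This says that $\widetilde P$ coincides with
$$
V(x,t)=|t|^\gamma\,\Pi\big(x\,|t|^{-\beta}\big),\qquad \gamma=\frac1{1-m}-\kappa\beta,
$$
for some function $\Pi$. By scaling, $V$ solves \eqref{pot} for all $t<0$. Its density has the form \eqref{typeII}, with $T=0$, $F=L\Pi$ and $\alpha=\gamma-2s\beta$. Part (ii) of Theorem \ref{ThmProfile} follows from Lemmas \ref{LemBounds} and \ref{LemComp}.

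(2) \emph{Convergence.} Let $Q$ be the potential of any solution, with extinction time shifted to $0$. For any sequence $\sigma_k\to\infty$, the scalings $S_k=S_{\sigma_k,\sigma_k^\beta}$ leave $V$ fixed. By Lemma \ref{LemSlide}, $S_kQ\to V_{\lambda_*}$, where $\lambda_*$ does not depend on the sequence. The mass of the limit is differentiable. So, by Lemma \ref{LemComp}, the quotient of the densities at $t=-1/2$ tends to $1$ uniformly. This is \eqref{conv}.

(3) \emph{Uniqueness.} Apply \eqref{conv} to another solution of the form \eqref{typeII}. Comparing maxima shows that it has the same $\alpha$, hence the same $\beta$. The supremum in \eqref{conv} is then independent of $t$, so the profile is $F_\lambda$.

(4) \emph{Bounds on $\beta$.} Equation \eqref{pot} for $V$ reads
\begin{equation}\label{profpot}
F^m=\gamma\Pi-\beta\,y\cdot\nabla\Pi .
\end{equation}
Let $Y=\frac n2\Pi+y\cdot\nabla\Pi$, so that $LY=\frac{N+2s}2F+y\cdot\nabla F$. By the homogeneity of $G$, we have $\int\Pi\,LY=\int FY=0$. Multiplying \eqref{profpot} by $LY$ and integrating, we get the Pohozaev identity
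$$
\beta\int Y\,LY\,dy=\Big(\frac N{1+m}-\frac{N+2s}2\Big)\int F^{1+m}dy .
$$
The right-hand side is positive because $m<m_s$, and $\int Y\,LY\ge0$. So $\beta>0$.

Finally, \eqref{profpot} gives $(\gamma-2\beta)\Pi''(0)=(F^m)''(0)\le0$, while $\Pi''(0)<0$ by \eqref{HD}. Hence $\gamma\ge2\beta$, which is the upper bound in (iii).
\end{proof}

The conclusion extends to data that need not be bounded or integrable.

\begin{cor}\label{CorData}
Let $u_0\not\equiv0$ be rearranged, and assume that $|x|^{2s/(1-m)}u_0(x)\to0$ both as $|x|\to0$ and as $|x|\to\infty$. Let $u$ be the increasing limit of the solutions $u_k$ with data $\min\{u_0,k\}\mathbf 1_{B_k}$. Then $u$ vanishes at a finite time $T$ and satisfies \eqref{conv}.
\end{cor}

\begin{proof}
Fix $t_0>0$, and let $u_*$ be the very singular solution that vanishes at $t_0$. We have $u_0\le v+u_*(\cdot,0)$ for some nonnegative $v\in C_c^\infty$, and $G*v+P_*$ is a supersolution of \eqref{pot}. Hence $P_k(t_0)\le G*v$. By Lemma \ref{LemBounds}(i), $u_k(2t_0)\le C(1+r)^{-N-\delta}$ uniformly in $k$. So $u$ is a solution with data in $L^1\cap L^\infty$ from time $2t_0$ on. For small $t_0$ these data are nontrivial, and Theorem \ref{ThmAsymp} applies.
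\end{proof}

\noindent {\bf Remark.} It is not enough to assume that $|x|^{2s/(1-m)}u_0$ is bounded, as the very singular solution itself shows.

\section{Appendix: Radial potentials and equilibrium measures}

We prove Lemma \ref{LemLayers}. Since $\sH1=1$ and $\sD1=0$, we may take $f_\infty=0$ in (i) and (ii). Put
$$
H(r)=c\int_0^\infty v\big(\sqrt{r^2+y}\,\big)\,y^{s-1}dy,\qquad \Lambda=-H' .
$$
By admissibility, $H=O(r^{-\kappa})$ and $\Lambda=O(r^{-\kappa-1})$. In the variable $r^2$, the function $H$ is a multiple of the Abel integral of order $s$ of $v$, taken from infinity. In the same variable, $\int\Lambda\mu_\rho\,d\rho$ is a positive multiple of the Abel integral of order $1-s$ of $-dH/d(r^2)$. These two integrals compose to an ordinary integral. So $v=\int_0^\infty\Lambda\mu_\rho\,d\rho$ for the right choice of $c>0$.

By Riesz's theorem and the symmetry of $G$, we have $\int\mu_r\,(G*\mu_\rho)\,dx=\omega\min\{r,\rho\}^n$. Hence
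$$
\bar f(r)=\int_r^\infty\Lambda\,d\rho+r^{-n}\int_0^r\rho^n\Lambda\,d\rho .
$$
Differentiating, we find $\sH f=H$ and $r^{n+2}\sD f=\int_0^r\rho^n\Lambda\,d\rho$. This proves (i) and (ii).

The function $G*\mu_1$ equals $1$ in the unit ball and decreases to $0$ outside. So, for $x\ne0$, the function $\Gamma(\rho)=G*\mu_\rho(x)=G*\mu_1(x/\rho)$ increases from $0$ to $1$, and $\Gamma=O(\rho^n)$ near $0$. Integration by parts gives
$$
f(x)=f_\infty+\int_0^\infty\Lambda\,\Gamma\,d\rho=\int_0^\infty\sH f\,d\Gamma ,
$$
which proves (iii). Finally, $\omega r^n\bar f(r)=\int v\,(G*\mu_r)\,dx\to\int v$, and $r^n\sH f\to0$ by (i). This proves (iv).

\section*{Comments and open problems}

\noindent $\bullet$ Radial monotonicity is needed in our proof to make the coefficient \eqref{coef} monotone, and we prove nothing about data that are not rearranged. Is the anomalous solution stable under nonradial perturbations? Are there other extinction profiles?

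\noindent $\bullet$ The sliding argument gives no rate of convergence in \eqref{conv}. We expect a power of $T-t$.

\noindent $\bullet$ The dependence of $\beta$ on $m$ remains to be described. We expect that $\beta\to0$ as $m\to m_s$, and that the upper bound in Theorem \ref{ThmProfile}(iii) is attained in the limit $m\to0$.

\noindent $\bullet$ The transformations of \cite{STV} need a profile equation in divergence form, so they do not apply to $F$. Do the models with fractional pressure considered there also have anomalous solutions of finite mass?

\begin{thebibliography}{99}\small

\bibitem{BC} Ph. B\'enilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981, 23--39.

\bibitem{BBG} E. Berchio, M. Bonforte, G. Grillo, Smoothing effects and extinction in finite time for fractional fast diffusions on Riemannian manifolds, arXiv:2405.17126.

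\bibitem{BV} M. Bonforte, J. L. V\'azquez, Quantitative local and global a priori estimates for fractional nonlinear diffusion equations, \emph{Adv. Math.} 250 (2014), 242--284.

\bibitem{BPQ} M.-E.-M. Boudaoud, A. de Pablo, F. Quir\'os, Fractional very fast diffusion equations in Lebesgue spaces: uniqueness and smoothing effects, arXiv:2609.12703.

\bibitem{CD} H. Chang Lara, G. D\'avila, Regularity for solutions of non local parabolic equations, \emph{Calc. Var. Partial Differential Equations} 49 (2014), 139--172.

\bibitem{DGM} A. Ducrot, T. Giletti, H. Matano, Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations, \emph{Trans. Amer. Math. Soc.} 366 (2014), 5541--5566.

\bibitem{FZ} J. Fang, X.-Q. Zhao, Bistable traveling waves for monotone semiflows with applications, \emph{J. Eur. Math. Soc.} 17 (2015), 2243--2288.

\bibitem{FLS} R. L. Frank, E. Lenzmann, L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, \emph{Comm. Pure Appl. Math.} 69 (2016), 1671--1726.

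\bibitem{GP} V. A. Galaktionov, L. A. Peletier, Asymptotic behaviour near finite-time extinction for the fast diffusion equation, \emph{Arch. Rational Mech. Anal.} 139 (1997), 83--98.

\bibitem{JX} T. Jin, J. Xiong, A fractional Yamabe flow and some applications, \emph{J. Reine Angew. Math.} 696 (2014), 187--223.

\bibitem{King} J. R. King, Self-similar behaviour for the equation of fast nonlinear diffusion, \emph{Phil. Trans. Roy. Soc. London A} 343 (1993), 337--375.

\bibitem{KY} T. K\"onig, M. Yu, Sharp extinction rates for positive solutions of fast diffusion equations, arXiv:2411.04783.

\bibitem{Landkof} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem{MP} R. Mikulevi\v{c}ius, H. Pragarauskas, On the Cauchy problem for integro-differential operators in H\"older classes and the uniqueness of the martingale problem, \emph{Potential Anal.} 40 (2014), 539--563.

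\bibitem{PQRV} A. de Pablo, F. Quir\'os, A. Rodr\'{\i}guez, J. L. V\'azquez, A general fractional porous medium equation, \emph{Comm. Pure Appl. Math.} 65 (2012), 1242--1284.

\bibitem{PZ} M. A. Peletier, H. Zhang, Self-similar solutions of a fast diffusion equation that do not conserve mass, \emph{Differential Integral Equations} 8 (1995), 2045--2064.

\bibitem{dPS} M. del Pino, M. S\'aez, On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$, \emph{Indiana Univ. Math. J.} 50 (2001), 611--628.

\bibitem{Rubin} B. S. Rubin, One-dimensional representation, inversion, and certain properties of the Riesz potentials of radial functions, \emph{Math. Notes} 34 (1983), 751--757.

\bibitem{STV} D. Stan, F. del Teso, J. L. V\'azquez, Transformations of self-similar solutions for porous medium equations of fractional type, \emph{Nonlinear Anal.} 119 (2015), 62--73.

\bibitem{Vaz} J. L. V\'azquez, Barenblatt solutions and asymptotic behaviour for a nonlinear fractional heat equation of porous medium type, \emph{J. Eur. Math. Soc.} 16 (2014), 769--803.

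\bibitem{VPQR} J. L. V\'azquez, A. de Pablo, F. Quir\'os, A. Rodr\'{\i}guez, Classical solutions and higher regularity for nonlinear fractional diffusion equations, \emph{J. Eur. Math. Soc.} 19 (2017), 1949--1975.

\bibitem{VV} J. L. V\'azquez, B. Volzone, Optimal estimates for fractional fast diffusion equations, \emph{J. Math. Pures Appl.} 103 (2015), 535--556.

\end{thebibliography}

\end{document}
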